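# $C^0$-small symplectomorphisms of rational and ruled surfaces and of products of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every rational or ruled symplectic four-manifold, with any symplectic form, a symplectomorphism sufficiently $C^0$-close to the identity is symplectically isotopic to it. We prove the same for a class of surface bundles that contains all products of closed surfaces.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic manifold, and let $\mathrm{Symp}_0(M)$ be the identity component of $\mathrm{Symp}(M)$ in the $C^\infty$-topology. Is $\mathrm{Symp}_0(M)$ closed in $\mathrm{Symp}(M)$ for the $C^0$-topology? This question appears in Lalonde–McDuff–Polterovich [LMP].

**Previous results.** The answer is yes for surfaces. It is also yes, trivially, when the group of homologically trivial symplectomorphisms is connected. That is the case for $\mathbb{CP}^2$, for $S^2$-bundles over $S^2$ [Gr, AM], and for rational surfaces of type $\mathbb A$ with $c_1\cdot[\omega]>0$ [LLW]. Jannaud [Ja] treated powers of Dehn–Seidel twists in certain Liouville domains.

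The best result I know for closed four-manifolds is due to Atallah, Mak and Wu [AMW]: if $X$ is a rational surface of type $\mathbb D$ with $c_1\cdot[\omega]>0$, then $\mathrm{Ham}(X)$ is a $C^0$-connected component of $\mathrm{Symp}(X)$. Their proof uses the computation of the symplectic mapping class group in [LLW]. They ask about type $\mathbb E$, and for examples where that group is unknown.

**New results.** Say that $M$ has *property* (R) if there is $\varepsilon>0$ such that every $f\in\mathrm{Symp}(M)$ with $d_{C^0}(f,\mathrm{id})<\varepsilon$ lies in $\mathrm{Symp}_0(M)$.

**Theorem A.** *Let $X$ be $\mathbb{CP}^2$, or a blow-up at any number of points of an $S^2$-bundle over a closed oriented surface. Then $(X,\omega)$ has property* (R) *for every symplectic form $\omega$.*

This removes the type, positivity and rationality hypotheses of [AMW].

For the second theorem, let $(B,\sigma_B)$ and $(G,\sigma_G)$ be closed symplectic surfaces of positive genus. Let $\gamma_1,\dots,\gamma_g\subset B$ be disjoint circles whose complement is connected and planar.

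**Theorem B.** *Cut $(B\times G,\sigma_B+\sigma_G)$ along the hypersurfaces $\gamma_i\times G$, and reglue by arbitrary symplectomorphisms of $G$. The resulting symplectic manifold has property* (R).

This covers all products of surfaces of positive genus, including the standard $T^4$. It also covers the product of $S^1$ with the mapping torus of any symplectomorphism of $G$, for instance the Kodaira–Thurston manifold.

**Corollary C.** *Let $M$ be as in Theorem A or B.*

1. *$\mathrm{Symp}_0(M)$ is $C^0$-open and $C^0$-closed in $\mathrm{Symp}(M)$, and is the $C^0$-connected component of the identity. For rational surfaces this group is $\mathrm{Ham}(M)$.*
2. *The map $\pi_0\mathrm{Symp}(M)\to\pi_0\overline{\mathrm{Symp}}(M)$ is injective, where the closure is taken in $\mathrm{Homeo}(M)$.*
3. *If $M$ is as in Theorem A or is a product of surfaces, then $\mathrm{Ham}(M)$ is $C^0$-closed in $\mathrm{Symp}(M)$.*

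We do not claim that the isotopies we construct are $C^0$-small, and we do not settle the question for general four-manifolds.

**Method.** Like [AMW], we use holomorphic rulings and inflation. The use of a Donaldson divisor to study $\mathrm{Symp}$ goes back to Coffey [Co]. We fix such a divisor $\Sigma$ and follow the fibres of the ruling that are nodal or tangent to $\Sigma$. The main new step is Lemma 5. It confines these fibres along a path of almost complex structures on which we have no bounds near $\Sigma$. Surface topology then gives a smooth isotopy from the identity to $f$, and inflation makes it symplectic.

## 2. Standard tools

All almost complex structures are $\omega$-tame. We identify homology classes with their Poincaré duals. We freely use Gromov compactness, generic transversality, positivity of intersections, adjunction and automatic transversality [MS, HLS].

**(T1) Patching** (Sévennec). For tame $J,J'$ put $S=(J'+J)^{-1}(J'-J)$. Then $S$ anticommutes with $J$, and $J'=J(1+S)(1-S)^{-1}$. Tameness of $J'$ reads $\omega((1-S)v,J(1+S)v)>0$ for $v\ne0$, which is a convex condition on $S$. So replacing $S$ by $\chi S$, for a function $0\le\chi\le1$, interpolates tamely between $J$ and $J'$. The interpolation agrees with $J$ wherever $J=J'$, and it preserves every plane preserved by both.

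**(T2) Moser.** Let $\Phi_t$ be a path of diffeomorphisms from the identity to $f\in\mathrm{Symp}$. If the loop $\Phi_t^*\omega$ is contractible among symplectic forms cohomologous to $\omega$, then $f\in\mathrm{Symp}_0$.

**(T3) Surfaces.** Diffeomorphisms here preserve orientation, and marked points count as punctures.

* (a) If a surface has boundary or has negative Euler characteristic, the components of its diffeomorphism group rel boundary are contractible [EE, ES]. Also, $\mathrm{Diff}_0(T^2)$ retracts to the translations [EE].
* (b) On a torus, or on a surface without boundary of negative Euler characteristic, a diffeomorphism acting on $\pi_1$ by an inner automorphism is isotopic to the identity [FM].
* (c) Let $S\subset S'$ be a subsurface whose components have negative Euler characteristic, such that no complementary component is an unmarked disc. The kernel of $\mathrm{Mod}(S)\to\mathrm{Mod}(S')$ is generated by twists about circles bounding complementary once-marked discs, and by elements $T_aT_b^{-1}$ where $a,b$ bound a complementary unmarked annulus [PR], [FM, Theorem 3.18].

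**(T4) Hind–Ivrii** [HI, Theorem 1.1]. Let $V$ be a standard symplectic neighbourhood of a closed symplectic surface $\Sigma$ in a four-manifold. The space of symplectic surfaces in $V$ homologous to $\Sigma$ is weakly contractible. In particular, each of them is carried to $\Sigma$ by a Hamiltonian isotopy supported in $V$.

**(T5) Bishop** [Bi]. In a complex manifold, a sequence of analytic curves of bounded area has a subsequence converging to an effective holomorphic cycle. The convergence holds for the currents, and locally in the Hausdorff sense for the supports. Moreover, an analytic curve of finite area in the complement of an analytic subset has analytic closure.

## 3. The ruling and the divisor

Theorem A holds for $\mathbb{CP}^2$ and for $S^2$-bundles over $S^2$ by [Gr, AM]. In the other cases, by [Mc, LL], $(X,\omega)$ is a $k$-fold symplectic blow-up of an $S^2$-bundle with symplectic fibres over a surface of genus $g$, with $k+g\ge1$.

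Let $F$ be the fibre class, let $E_1,\dots,E_k$ be the exceptional classes, and put $E_i'=F-E_i$. Then $F^\perp$ is spanned by $F$ and the $E_i$. The genus zero Gromov–Witten invariants of $E_i$, of $E_i'$, and of $F$ through a point are equal to $1$. Normalise $\omega(F)=1$.

**Lemma 1.** *Suppose all $E_i,E_i'$ are represented by embedded $J$-spheres, denoted by the same letters. Then every genus zero stable $J$-curve in class $F$ is an embedded sphere or one of the nodal curves $E_i\cup E_i'$. These curves, called* leaves, *partition $X$. The smooth leaves are the fibres of a smooth fibration of $X\setminus\bigcup(E_i\cup E_i')$, which varies smoothly with $J$.*

*Proof.* Suppose $k\ge1$. Every irreducible $J$-curve meets $F=E_i+E_i'$ nonnegatively. Since $F^2=0$, each component $A$ of a stable curve in class $F$ has $A\cdot F=0$. So $A$ is one of the $E_i,E_i'$ or is disjoint from all of them. By connectedness, either the curve is some $E_i\cup E_i'$, or all its components are orthogonal to $F$ and to the $E_i$. In the latter case their classes lie in $\mathbb ZF$. If $k=0$, then $g\ge1$ and all spherical classes lie in $\mathbb ZF$ anyway.

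A stable curve in class $F$ with all components in $\mathbb ZF$ is irreducible and simple, hence embedded by adjunction. There is a leaf through each point by the Gromov–Witten invariant, and only one because $F^2=0$. The last assertion is automatic transversality. ∎

**Lemma 2.** *There is a connected embedded symplectic surface $\Sigma\subset X$ such that*
$$[\omega]=b[\Sigma]+cF+\sum e_iE_i,\qquad b,c,e_i>0. \tag{1}$$
*Moreover, $[\Sigma]$ is divisible by $2$, $\Sigma^2>0$, $\omega(\Sigma)>1$, $\Sigma\cdot E_i\ge2$, $\Sigma\cdot E_i'\ge2$, and*
$$m:=\Sigma\cdot F\ge4,\qquad r:=m(2-2g)-\chi(\Sigma)\ge3 .$$

*Proof.* The classes $[\omega]-cF-\sum e_iE_i$ with small $c,e_i>0$ fill an open subset of the hyperplane $\{x\cdot F=1\}$. Choose a rational one. It is represented by a symplectic form $\omega'$ close to $\omega$, so some $\omega'$-compatible $J'$ is $\omega$-tame.

Donaldson [Do] gives connected surfaces dual to $\ell[\omega']$ for large divisible $\ell$, whose tangent planes are $O(\ell^{-1/2})$-close to $J'$-complex lines. They are therefore $\omega$-symplectic. The remaining conditions hold for large divisible $\ell$. For the last one, note that $-\chi(\Sigma)=\Sigma^2-c_1(\Sigma)$ grows quadratically in $\ell$. ∎

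Call $J$ *admissible* if it satisfies the hypothesis of Lemma 1 and makes $\Sigma$ holomorphic. The *defect* of a leaf $L$ is $\delta(L)=m-\#(L\cap\Sigma)\ge0$. For admissible $J$,
$$\sum_L\delta(L)=r. \tag{2}$$
Indeed, the space of smooth leaves is a connected surface of finite type with Euler characteristic $(\chi(X)-3k)/2=2-2g-k$. Remove from $\Sigma$ its points on nodal leaves, and project the rest to this surface. The projection is proper of degree $m$. It is locally quasiregular, because its differential is complex linear for the structure induced by $J$ on the normal bundle of the leaves. So it is a branched covering, and (2) is the Riemann–Hurwitz formula.

A leaf is *special* if it is nodal or has positive defect. An admissible $J$ is *simple* if it has $r$ distinct smooth leaves of positive defect. By (2), each of these then has exactly one tangency with $\Sigma$, of multiplicity two. All other leaves, including the nodal ones, meet $\Sigma$ transversally at $m$ smooth points.

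**Lemma 3.** *Along a smooth path of admissible structures, simplicity is an open condition. Where it holds, the special leaves and their tangency points vary smoothly.*

*Proof.* At a tangency $q$ choose coordinates $(z,w)$, complex linear at $q$, in which the leaves are $\{z=\text{const}\}$. The Cauchy–Riemann equation forces the leading term of the graph $\Sigma$ to be holomorphic. Hence
$$\Sigma=\{z=\lambda w^2+O(|w|^3)\},\qquad\lambda\ne0. \tag{3}$$
Tangencies are the zeros of the natural section of $\mathrm{Hom}_{\mathbb C}(T\Sigma,TX/T(\text{leaves}))$. By (3) these zeros are nondegenerate, so they persist smoothly. By (2) no others appear. ∎

**Lemma 4.** *There is a simple $J_0$ that is integrable near $D=\Sigma\cup F_1\cup\dots\cup F_{r+k}$, where the $F_j$ are its special leaves.*

*Proof.* We start with a general remark. Let $C$ be an embedded $J$-curve, with $J$ integrable near a finite set $S\subset C$. Then there is an integrable structure near $C$ that agrees with $J$ along $C$ and near $S$. To see this, use holomorphic coordinates near $S$ to obtain there a complex normal bundle, a holomorphic structure on it, and a tubular embedding. Extend all three over $C$, keeping the embedding complex linear along the zero section. Then push forward the complex structure of the total space. The result is tame near $C$, so it can be patched in by (T1).

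Thus we may start with $J$ integrable near $\Sigma$ and making $\Sigma$ holomorphic. No $J$-sphere of area at most $1$ lies in a tubular neighbourhood of $\Sigma$, because $\omega(\Sigma)>1$. Perturb $J$ generically outside a smaller neighbourhood, and apply transversality with tangency conditions [CM, §6]. The $E_i,E_i'$ become embedded and transverse to $\Sigma$, with nodes off $\Sigma$. Smooth leaves of defect $\delta$ form a manifold of dimension $2-2\delta$, so $\delta\le1$. By (2), $J$ is simple.

At each node choose a chart, complex linear at the node, in which the branches are the axes, and patch in its standard structure. Then apply the remark to each component of each special leaf, with $S$ consisting of the node, if any, and the points on $\Sigma$. The special leaves stay holomorphic, so the new structure is simple. ∎

Fix $J_0$ and $D$. A smooth rational curve of square zero in a complex surface has a neighbourhood biholomorphic to a disc times $\mathbb P^1$. For a nodal leaf, apply this after contracting $E_i'$. So the leaves of $J_0$ are the fibres of a smooth map $\pi:X\to B$ onto a closed oriented surface, and $\pi$ is a holomorphic function near each $F_j$.

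Let $q_j\in F_j$ be the tangency point or node. There is a holomorphic chart $c_j$ at $q_j$ in which
$$\pi=z,\quad\Sigma=\{z=w^2\}\qquad\text{or}\qquad\pi=zw,\quad\Sigma=\emptyset. \tag{4}$$

## 4. Confinement of the special leaves

Put $W=X\setminus D$. Choose a finite connected graph $K\subset W$ such that $\pi_1K\to\pi_1W$ is onto. Then choose a compact regular neighbourhood $N$ of $D$, disjoint from $K$, such that $J_0$ is integrable near $N$ and:

$(*)$ *Every compact irreducible $J_0$-curve in $N$ of area at most $1$ lies in a fibre of $\pi$.*

This holds for small $N$. Otherwise, by (T5), a sequence of counterexamples would converge to a cycle of area at most $1$ supported in $D$. That cycle cannot contain $\Sigma$. So the curves eventually lie near a single $F_j$, where the holomorphic function $\pi$ is constant on them.

The classes $[F_j]\in H_2(N)=H_2(D)$ are pairwise distinct.

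**Lemma 5.** *There is an open neighbourhood $U\subset N$ of $D$ with the following property. If $J$ is admissible and equals $J_0$ outside $U$, then every special leaf of $J$ contained in $N$ is contained in $\operatorname{int}N$.*

*Proof.* Suppose not. Then there are neighbourhoods $U_n$ shrinking to $D$, admissible $J_n$ equal to $J_0$ outside $U_n$, and special leaves $L_n\subset N$ containing points $x_n\to x\in\partial N$.

Outside $\overline{U_n}$, the curve $L_n$ is $J_0$-holomorphic. Its area there is at most $1$, because $\omega$ is positive on all of $L_n$. By (T5), a subsequence converges off $D$ to a holomorphic cycle $T$ of area at most $1$ whose support contains $x$. Also by (T5), the closure of this support is a compact analytic curve in $N$. By $(*)$, its component through $x$ is a nonspecial fibre $F_b$ of $\pi$. Since $F_b$ has area $1$, we have $T=F_b\setminus\Sigma$ with multiplicity one.

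Let $Q$ be $F_b$ with small open discs $\Delta_1,\dots,\Delta_m$ around $F_b\cap\Sigma$ removed. Because the multiplicity is one, $L_n$ contains a graph $Q_n$ over $Q$ for large $n$, and $Q_n$ converges smoothly to $Q$. Take the discs so small that $Q$ has larger area than every $E_i$ and $E_i'$. Then $L_n$ is not nodal. So it is a sphere, and $L_n\setminus Q_n$ consists of $m$ discs $\Delta_{n,i}$.

Join $\partial\Delta_{n,i}$ to $\partial\Delta_i$ by a thin annulus missing $\Sigma$. Together with the two discs, this gives a closed cycle. Its intersection number with $\Sigma$ is even, since $[\Sigma]$ is divisible by $2$. As $\Delta_i\cdot\Sigma=1$, the disc $\Delta_{n,i}$ must meet $\Sigma$. Thus $L_n$ is smooth and meets $\Sigma$ in at least $m$ points. So it is not special, a contradiction. ∎

**Proposition 6.** *Let $f\in\mathrm{Symp}(X)$ satisfy $f(\Sigma)=\Sigma$, and suppose $f|_D$ is homotopic in $U$ to the inclusion. Then there is a smooth path $J_t$ of simple structures from $J_0$ to $f_*J_0$ whose special leaves $F_{j,t}$ lie in $N$, with $F_{j,0}=F_j$ and $F_{j,1}=f(F_j)$.*

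*Proof.* By (T1) there is a structure $J'$ preserving $T\Sigma$, equal to $f_*J_0$ near $f(D)$ and to $J_0$ outside $U$. Join $J'$ to $f_*J_0$ by a path that is constant near $f(D)$. Every structure on this path is simple, with special leaves $f(F_j)$. It remains to join $J_0$ to $J'$.

By (T1) there is a path $I_t$ from $J_0$ to $J'$ that preserves $T\Sigma$ and equals $J_0$ outside $U$. By (1), every nonconstant $I_t$-sphere has nonzero intersection number with some component of $D$, so it meets $D$. Hence every somewhere injective $I_t$-sphere of area at most $1$ has injective points in $U\setminus\Sigma$.

Perturb the path generically in $U\setminus\Sigma$, fixing its ends. For $0<t<1$ there are then no such spheres with $c_1\le0$, since their parametrised moduli space has dimension $2c_1-1<0$. As $c_1(E_i)=c_1(E_i')=1$, the stable curves in these classes are embedded spheres. So every $I_t$ is admissible.

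Consider the statement: $I_t$ is simple and its special leaves lie in $\operatorname{int}N$. It holds at $t=0$, and it is open by Lemma 3. Suppose it holds on $[0,t_0)$. There the special leaves vary smoothly, so the $j$-th one keeps its class $[F_j]\in H_2(N)$.

The nodal leaves vary smoothly up to $t_0$. Along a subsequence $t\to t_0$, the $r$ tangent leaves Gromov-converge to leaves of $I_{t_0}$ in $N$, and they keep their classes in $H_2(N)$. Since the $[F_j]$ are distinct, these limits are distinct from each other and from the nodal leaves. So the limits are smooth, the convergence is smooth, and each limit is tangent to $\Sigma$. Therefore $I_{t_0}$ is simple, with all special leaves in $N$. By Lemma 5 they lie in $\operatorname{int}N$.

The statement thus holds for all $t$. At $t=1$, the classes in $H_2(N)$ identify the $j$-th special leaf with $f(F_j)$. ∎

## 5. A smooth isotopy

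Let $\mathcal P$ be the convex set of closed $2$-forms on $X$ that are positive on $\Sigma$, positive on the fibres of $\pi$ away from the nodes, and tame $J_0$ at every $q_j$.

**Proposition 7.** *Let $f$ be as in Proposition 6, and suppose also that $f|_K$ is homotopic to the inclusion in $X\setminus N$. Then there is a path of diffeomorphisms $\Phi_t$ from the identity to $f$ with $\Phi_t^*\omega\in\mathcal P$.*

*Proof.* Take $J_t$ from Proposition 6, reparametrised to be constant near both ends. Put $D_t=\Sigma\cup\bigcup F_{j,t}$, and let $q_{j,t}$ be the tangency point or node of $F_{j,t}$. Steps 1–3 put the rulings into a standard form near the special leaves.

**Step 1: charts.** We find a smooth family of charts $c_{j,t}$ at $q_{j,t}$, complex linear for $J_t$ at the origin, with $c_{j,0}=c_j$ and $c_{j,1}=f\circ c_j$. They will take the two branches of $D$ in (4) to the corresponding branches of $D_t$.

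First ignore the end conditions. At a node such charts clearly exist. At a tangency, start from (3). Every cubic monomial in $w,\bar w$ is divisible by $w^2$ or $\bar w^2$. So Taylor's formula gives
$$\Sigma=\{z=A(w)w^2+A'(w)\bar w^2\},\qquad A(0)=\lambda,\quad A'(0)=0,$$
with $A,A'$ smooth in $(w,t)$. The map $(z,w)\mapsto(A(w)z+A'(w)\bar z,\,w)$ is a chart of the required kind.

The end conditions can be met because the group of germs that preserve both model branches and are complex linear at $0$ is smoothly path connected. Indeed, conjugate such a germ by $(z,w)\mapsto(s^2z,sw)$ at a tangency, or by $(sz,sw)$ at a node, and let $s\to0$. The limit is $(\mu^2z,\mu w)$, respectively $(\lambda z,\mu w)$, with $\lambda,\mu\in\mathbb C^*$.

**Step 2: defining functions.** We find a smooth family of complex functions $\zeta_{j,t}$ near $F_{j,t}$ with the following properties. They vanish exactly on $F_{j,t}$, are submersions away from the node, and equal the model function (4) in the chart $c_{j,t}$. At the ends, $\zeta_{j,0}=\pi$ and $\zeta_{j,1}=\pi\circ f^{-1}$.

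Isotopy extension gives diffeomorphisms $\psi_t$ with $\psi_0=\mathrm{id}$, $\psi_t(F_j)=F_{j,t}$ and $\psi_tc_j=c_{j,t}$. The functions $\pi\psi_t^{-1}$ satisfy everything except the condition at $t=1$. On each sphere of $f(F_j)$, the normal derivatives of $\pi\psi_1^{-1}$ and $\pi f^{-1}$ differ by a map to $GL^+(2,\mathbb R)$ that is the identity near $q_{j,1}$. This map is null-homotopic relative to a neighbourhood of that point, because $\pi_2GL^+(2,\mathbb R)=0$. Use the null-homotopy to match the normal derivatives, and then interpolate linearly. Do both while $J_t$ is constant.

**Step 3: making the levels holomorphic.** We modify $J_t$ near $F_{j,t}$ so that the nearby levels of $\zeta_{j,t}$ become holomorphic. Near $q_{j,t}$ use $(c_{j,t})_*i$.

Along the rest of $F_{j,t}$, put $V_t=\ker d\zeta_{j,t}$. Choose a $J_t$-invariant complement $H_t$ that equals $T\Sigma$ along $\Sigma$. Use $J_t$ on $H_t$, and on $V_t$ use the structure induced through $V_t\cong TX/H_t$.

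These two structures agree with $J_t$ at $q_{j,t}$ and along $F_{j,t}$ respectively, so they are tame nearby. Both preserve $V_t$ and $T\Sigma$. Patch them to each other, and then to $J_t$, by (T1). Nothing changes at $t=0,1$. The $F_{j,t}$ are still leaves, so the new structures are simple.

**Step 4: trivialising the rulings.** With the $\zeta_{j,t}$ as charts, the leaf spaces form a smooth bundle of closed surfaces over $[0,1]$. Trivialise it compatibly with these charts. This gives maps $p_t:X\to B$, with $p_0=\pi$, whose fibres are the leaves.

Choose vector fields $v_t$ tangent to $\Sigma$ that satisfy $dp_t(v_t)+\partial_tp_t=0$ and generate the motion of $c_{j,t}$ near $q_{j,t}$. They exist locally, because $p_t$ and $p_t|_\Sigma$ are submersions away from the $q_{j,t}$. A partition of unity gives them globally. Their flow $\phi_t$ satisfies
$$p_t\phi_t=\pi,\qquad\phi_t(\Sigma)=\Sigma,\qquad\phi_tc_j=c_{j,t}\ \text{ near }0.$$
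Hence $\phi_t^*\omega\in\mathcal P$. The map $h=\phi_1^{-1}f$ preserves $\Sigma$, permutes the fibres of $\pi$, and is the identity near each $q_j$.

Since $\phi_t(D)=D_t\subset N$, the maps $\phi_t^{-1}$ send $X\setminus N$ into $W$. Therefore $h|_K$ is homotopic in $W$ to $\phi_1^{-1}|_K$, and hence to the inclusion. So $h$ acts on $\pi_1W$ by an inner automorphism.

**Step 5: deforming $h$ to the identity.** Let $\mathcal G$ be the group of diffeomorphisms of $X$ that preserve $\Sigma$, permute the fibres of $\pi$, respect the orientations of both, and are complex linear near the origin of each chart $c_j$. This group preserves $\mathcal P$. It suffices to find a path $h_s$ in $\mathcal G$ from the identity to $h$, since $\phi_t$ followed by $\phi_1h_s$ is then the required path.

The space $W$ is a bundle over $B^\circ=B\setminus\{\pi(q_j)\}$ whose fibre is an $m$-punctured sphere. As $r\ge3$, the surface $B^\circ$ is aspherical and $\pi_1B^\circ$ has trivial centre.

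The map of $B$ induced by $h$ is the identity near the punctures and acts on $\pi_1B^\circ$ by an inner automorphism. By (T3)(b),(c), it is isotopic to the identity through maps that are rotations near the punctures. Lift this isotopy to $\mathcal G$ as in Step 4, using $(e^{2i\theta}z,e^{i\theta}w)$ at tangencies and $(e^{2i\theta}z,w)$ at nodes. We may now assume that $h$ covers the identity, is the identity near the nodes, and equals $(z,\pm w)$ near the tangencies.

The element of $\pi_1W$ by which $h$ conjugates projects to the centre of $\pi_1B^\circ$. So it lies in the fundamental group of the fibre, which injects into $\pi_1W$. By (T3)(b), $h$ is isotopic to the identity on each nonspecial fibre, relative to its $m$ marked points. In particular it fixes these points, so the signs above are all $+$.

Let $\Delta$ be a very small disc around $\pi(q_j)$. Remove from $\pi^{-1}(\Delta)$ a polydisc around $q_j$ on which $h$ is the identity. What remains is a trivial bundle of marked surfaces $S$ over $\Delta$. Here $S$ is a disc with $m-2$ marked points at a tangency, and is two discs with at least two marked points each at a node. The map $h$ defines a family $\Delta\to\mathrm{Diff}(S,\partial S)$ whose mapping class becomes trivial in the marked sphere.

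At a tangency, the complement of $S$ in the sphere is a twice-marked disc, so this class is trivial by (T3)(c). At a node it is a power of $T_aT_b^{-1}$, where $\partial S=a\cup b$. Cut off the vertical vector field generating $(e^{i\theta}z,e^{-i\theta}w)$ outside the polydisc. Its flow lies in $\mathcal G$, and one full turn changes the class by $(T_aT_b^{-1})^{\pm1}$. So we can make the class trivial at nodes too.

We can therefore deform $h$ in $\mathcal G$ until it is the identity near every $F_j$. Over the rest of $B$, the map $h$ is a section of a bundle whose fibre is the identity component of the diffeomorphism group of the $m$-marked sphere. This fibre is contractible by (T3)(a), so $h$ deforms to the identity. ∎

## 6. Inflation and the proof of Theorem A

**Proposition 8.** *Every loop $\omega_t$ of symplectic forms in $\mathcal P$ of class $[\omega]$ is contractible among symplectic forms of class $[\omega]$.*

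*Proof.* We use Thurston's construction, and then explicit forms of the inflation of Lalonde–McDuff [LM] and Li–Usher [LU].

*Along the fibre.* Let $\sigma$ be an area form on $B$ of total area $c$, with $c$ as in (1). For $\eta\in\mathcal P$ and $\kappa\ge0$ we have $\eta+\kappa\pi^*\sigma\in\mathcal P$, and
$$(\eta+\kappa\pi^*\sigma)^2=\eta^2+2\kappa\,\eta\wedge\pi^*\sigma .$$
The form $\eta\wedge\pi^*\sigma$ is positive away from the nodes, and $\eta^2>0$ near the nodes. So $\eta+\kappa\pi^*\sigma$ is symplectic for large $\kappa$, uniformly for $\eta$ in compact sets. If $\eta$ is symplectic, then it is symplectic for all $\kappa\ge0$.

Now increase $\kappa$, and then interpolate linearly from $\omega_t$ to $\omega$. This fills the loop by a disc of symplectic forms $\omega_y\in\mathcal P$, $y\in D^2$. Their classes are $[\omega]+\kappa(y)cF$, with $\kappa\ge0$ and $\kappa=0$ on $\partial D^2$. It remains to correct the classes without changing the forms where $\kappa=0$.

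*Along $\Sigma$.* All $\omega_y$ tame $J_0$ on a fixed neighbourhood of the tangency points. Choose a $J_0$-complex normal bundle $\nu$ of $\Sigma$ that equals $\ker d\pi$ outside that neighbourhood. Every $\omega_y$ is positive on $\nu$. Choose a tubular neighbourhood $p:\nu\to\Sigma$ in which each $E_i$ is a union of fibres.

Let $\mu$ be the squared norm on $\nu$. Let $\alpha$ be a connection form with integral $1$ on the circles and $d\alpha=-p^*\beta$, where $\beta$ is a positive area form. This is possible since $\Sigma^2>0$. Let $\rho(\mu)$ be nondecreasing, equal to $-1$ near $0$, and zero outside a small interval. Then
$$\tau=d(\rho\alpha)=\rho'\,d\mu\wedge\alpha-\rho\,p^*\beta$$
is a smooth closed form dual to $\Sigma$. It satisfies $\tau^2\ge0$ and $\tau|_{E_i}\ge0$.

Because $\omega_y$ is positive on $T\Sigma$ and on $\nu$, both $\omega_y\wedge d\mu\wedge\alpha$ and $\omega_y\wedge p^*\beta$ are positive near $\Sigma$. So $\omega_y\wedge\tau\ge0$ for all $y$, provided the support of $\rho$ is small. Hence $\omega_y'=\omega_y+\kappa(y)b\,\tau$ is symplectic and positive on each $E_i$. By (1),
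$$[\omega'_y]=(1+\kappa)[\omega]-\kappa\sum e_iE_i .$$

*Along the $E_i$.* The $\omega_y'$-area of $E_i$ is $A=(1+\kappa)\omega(E_i)+\kappa e_i$. Apply the symplectic neighbourhood theorem with parameter $y\in D^2$. It identifies a neighbourhood of $E_i$ with a disc bundle $\{\mu<\mu_0\}\subset\mathcal O(-1)$ carrying the form
$$(A+\mu)p^*\beta+d\mu\wedge\alpha,\qquad\text{where now }d\alpha=p^*\beta,\quad\textstyle\int\beta=1 .$$
Add $s\,d(\rho\alpha)$, with $\rho$ as above and supported in $[0,\mu_0)$. This adds $sE_i$ to the class and gives
$$(A+\mu+s\rho)p^*\beta+(1+s\rho')\,d\mu\wedge\alpha ,$$
which is symplectic for $0\le s<A$. Take $s=\kappa(y)e_i<A$ for each $i$, using disjoint neighbourhoods.

The resulting forms have class $(1+\kappa(y))[\omega]$. Dividing by $1+\kappa(y)$ gives the required disc. ∎

**Proof of Theorem A.** Fix $K,N,U$ as in Section 4, and a standard symplectic neighbourhood $V\subset U$ of $\Sigma$. Choose $\varepsilon$ so small that, whenever $d_{C^0}(f_0,\mathrm{id})<\varepsilon$, the homotopy from the identity to $f_0$ along short geodesics keeps $\Sigma$ in $V$, $D$ in $U$, and $K$ in $X\setminus N$.

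Let $f_0$ be such a symplectomorphism. By (T4) there is a Hamiltonian isotopy $\psi_t$ supported in $V$ such that $f=\psi_1f_0$ preserves $\Sigma$. Then $f$ satisfies the hypotheses of Propositions 6 and 7. By Proposition 8 and (T2), $f\in\mathrm{Symp}_0(X)$. Hence $f_0\in\mathrm{Symp}_0(X)$. ∎

## 7. Proof of Theorem B

We cut $f$ along the hypersurfaces $\gamma_i\times G$, and compactify the pieces to ruled surfaces over $G$.

Equip $S^2\times G$ with a product form $\omega=\sigma+\sigma_G$ and a product complex structure $J_0$. Fix $z_1,\dots,z_n\in S^2$ with $n\ge2$, and put $Z_i=\{z_i\}\times G$. A diffeomorphism is *split* if it has the form $\mathrm{id}\times k_i$ near each $Z_i$. A $2$-form is *split* if near each $Z_i$ it is the sum of $\sigma$ and an area form on $G$. In families, these neighbourhoods are taken uniform.

Let $\mathcal S$ be the space of split symplectic forms of class $[\omega]$. Let $\mathcal S^+\subset\mathcal S$ consist of those positive on all spheres $S^2\times\{w\}$.

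**Lemma 9.** *Every compact family in $\mathcal S^+$ contracts to $\omega$ in $\mathcal S$. Moser's argument for families in $\mathcal S$ can be carried out with split diffeomorphisms.*

*Proof.* Choose $\sigma'\ge0$ on $S^2$, cohomologous to $\sigma$, equal to $\sigma$ near the $z_i$, and supported where the family is split. Put $\eta=\sigma'+\sigma_G$. Then $\eta^2\ge0$, and $\omega'\wedge\eta>0$ for every convex combination $\omega'$ of $\omega$ and a member of the family.

The split form $(\omega'+\kappa\eta)/(1+\kappa)$ is therefore symplectic for large $\kappa$, and for all $\kappa\ge0$ if $\omega'$ is symplectic. To contract the family, increase $\kappa$, interpolate linearly to $\omega$, and decrease $\kappa$.

Near $Z_i$, the derivative of a family of split forms is pulled back from $G$. After subtracting an exact form, the same holds for any primitive. The Moser flow is then split. ∎

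**Flattening.** Let $J=J_0$ near the $Z_i$. By Lemma 1, $J$-spheres foliate $S^2\times G$, and each meets each $Z_i$ once, transversally. Near $Z_i$ they are graphs of holomorphic maps $z\mapsto u(z,w)$, where $z$ is a coordinate centred at $z_i$ and each $u(z,\cdot)$ is a diffeomorphism of $G$.

Replace $u(z,w)$ by $u(\chi(|z|)z,w)$, where $\chi$ is nondecreasing, zero near $0$, and equal to $1$ outside a small interval. The leaves still form a fibration. They remain symplectic, since $z\mapsto\chi(|z|)z$ has nonnegative Jacobian. Near $Z_i$ they are now the discs $\{w=\text{const}\}$.

**Lemma 10.** *Let $P=S^2\setminus\{z_1,\dots,z_n\}$. Every $f\in\mathrm{Symp}_c(P\times G)$ is isotopic in that group to $\psi\times\mathrm{id}$ for some $\psi\in\mathrm{Symp}_c(P)$.*

*Proof.* Join $J_0$ to $f_*J_0$ by structures equal to $J_0$ near the $Z_i$, and flatten their rulings. Intersection with $Z_1$ gives fibrations $p_t:S^2\times G\to G$ with symplectic fibres. Here $p_0$ is the projection and $p_1=p_0f^{-1}$.

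As in Step 4 above, there is a split isotopy $\phi_t$ with $p_t\phi_t=p_0$. Then $\phi_1^{-1}f(z,w)=(\psi_w(z),w)$ for a family $\psi_w\in\mathrm{Diff}_c(P)$. By (T3)(a) this family is homotopic to a constant $\psi$, which we may take to be area preserving.

So there is a split path from the identity to $f'=f\circ(\psi\times\mathrm{id})^{-1}$ that pulls $\omega$ back into $\mathcal S^+$. By Lemma 9 there is a path $f_t$ of split symplectomorphisms from the identity to $f'$.

Near $Z_i$ we have $f_t=\mathrm{id}\times k_{i,t}$, where $k_{i,t}$ is a loop in $\mathrm{Symp}(G)$. Its flux up to time $t$ is the restriction of the flux of $f_t$, so it is independent of $i$. After composing $f_t$ with $(\mathrm{id}\times k_{1,t})^{-1}$, all these loops are Hamiltonian.

Now $\pi_1\mathrm{Ham}(G)=0$ [Po, §7.2]. Take the Hamiltonians generating contractions of these loops, and multiply them by cut-off functions of $z$. This gives a loop $\tilde k_t$ in $\mathrm{Symp}(S^2\times G)$, based at the identity, that agrees with $f_t$ near the $Z_i$. The path $\tilde k_t^{-1}f_t$ joins the identity to $f'$ in $\mathrm{Symp}_c(P\times G)$. ∎

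Let $H_s:Q\to M$ be a homotopy with $H_0^*\omega=H_1^*\omega$. Its *flux* is the class $[\lambda]\in H^1(Q;\mathbb R)$ that records the area swept by loops. If $Q$ is a closed oriented $3$-manifold, Stokes' theorem computes the swept volume:
$$\int_{[0,1]\times Q}H^*\omega^2=2\int_Q\lambda\wedge H_0^*\omega . \tag{5}$$

**Lemma 11.** *Let $A=(-a,a)\times\mathbb R/\mathbb Z$ with area form $dx\wedge d\vartheta$, and let $\gamma=\{x=0\}$. Let $e$ be a symplectic embedding of a neighbourhood of $\gamma\times G$ into $A\times G$. Suppose $e|_{\gamma\times G}$ is homotopic to the inclusion with zero flux. Then some element of $\mathrm{Symp}_c(A\times G)$ agrees with $e$ near $\gamma\times G$.*

*Proof.* Compactify $A$ to a sphere by adding two poles. The hypersurface $e(\gamma\times G)$ is homologous to $\gamma\times G$, so it separates the two polar copies of $G$. We construct the extension on the positive side; the negative side is identical. Let $R\subset S^2\times G$ be the closed region on the positive side. By (5), it has the same volume as $\{x>0\}\times G$.

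Collapse the boundary circles $e(\gamma\times\{w\})$ of $R$ to obtain a closed symplectic manifold $Y$ (a symplectic cut). Likewise compactify $\{x>0\}$ to a sphere $S_+$, with poles $z_1$ at $x=a$ and $z_2$ at $x=0$. The inclusion and $e$ induce symplectic embeddings $e_1,e_2$ into $Y$ of neighbourhoods of $Z_1,Z_2\subset S_+\times G$.

*The manifold $Y$ is an $S^2$-bundle over $G$ with sections $e_i(Z_i)$.* Choose $J$ on $S^2\times G$ equal to $J_0$ near the poles and to $e_*J_0$ near $e(\gamma\times G)$. Let $p:S^2\times G\to G$ be its ruling, parametrised by $Z_1$. Each leaf meets each $e(\{z\}\times G)$ once, transversally. So $p|_R$ is a disc bundle, and $u_z=p\circ e(z,\cdot)$, for $z\in\gamma$, is a loop in $\mathrm{Diff}(G)$.

Since $G$ is aspherical, $p$ is homotopic to the standard projection. Hence the loop $u_z$ is contractible as a loop of maps, and so in $\mathrm{Diff}(G)$ by (T3)(a). A contraction extends $p|_R$ to a sphere fibration of $R\cup_e(D^2\times G)\cong Y$, as claimed.

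*Identifying $Y$ with $S_+\times G$.* By [LL], Lemma 1 applies to $Y$. Take the ruling of a structure equal to $(e_i)_*J_0$ near both sections, and flatten it. Removing neighbourhoods of the sections leaves a bundle of annuli over $G$ with trivialised ends.

The structure group of this bundle is homotopy equivalent to $\mathbb Z$, generated by the Dehn twist. The class $[d\vartheta]$ is nonzero on the core of each annulus, and it vanishes on the surfaces $e_i(\{z\}\times G)$ at both ends. So the monodromy is trivial, and the bundle is trivial relative to its ends.

We obtain a diffeomorphism $\phi:S_+\times G\to Y$ that takes spheres to leaves and has the form $e_i\circ(\mathrm{id}\times k_i)$ near $Z_i$. The form $\phi^*\omega$ has the same volume as the product form and the same area on $G$. So it lies in $\mathcal S^+$. By Lemma 9 we may assume that $\phi$ is symplectic. Precomposing with $\mathrm{id}\times k_1^{-1}$, we may also assume $k_1=\mathrm{id}$.

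*Removing $k_2$.* Restrict $\phi$ to the product of a meridian with $G$, and continue by the reverse of the given homotopy. This is a homotopy of zero flux in $A\times G$ from $w\mapsto(z,w)$ to $w\mapsto(z',k_2(w))$, for some $z,z'\in A$. Because the area form of $A$ is exact, its projection to $G$ is a homotopy of zero flux from the identity to $k_2$.

Thus $k_2\in\mathrm{Symp}_0(G)$. A loop of self-maps of $G$ based at the identity has zero flux if the genus is at least two, and has the flux of a loop of translations if $G$ is a torus. So $k_2$ is Hamiltonian.

Let $H_t$ generate $k_2^{-1}$. Precompose $\phi$ with the time-one flow of $\chi(x)H_t(w)$, where $\chi=1$ near $0$ and $\chi=0$ near $a$. The result equals $e$ near $x=0$ and the identity near $x=a$. ∎

**Proof of Theorem B.** Let $M$ be the reglued manifold. Choose disjoint thin annuli $A_i$ around the $\gamma_i$, and put $P=B\setminus\bigcup\gamma_i$. Over $P$ and over each $A_i$, the manifold $M$ is a symplectic product. Each of these base surfaces is symplectomorphic to a punctured sphere.

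Let $d_{C^0}(f,\mathrm{id})<\varepsilon$, and let $\theta\in H^1(M;\mathbb R)$ be the flux of the short geodesic homotopy. Represent $\theta$ by a closed form that equals $c_i\,d\vartheta+\theta_i$ on $A_i\times G$, with $\theta_i$ pulled back from $G$. By (5), $c_i$ is proportional to the signed volume between $\gamma_i\times G$ and its image. So $c_i=O(\varepsilon)$.

Let $\xi_t$ be the symplectic flow of flux $-t\theta$ defined by this form. Over $A_i$ it is a translation in $x$ of speed $|c_i|$ times a flow on $G$. For small $\varepsilon$, the map $\xi_1f$ therefore satisfies the hypothesis of Lemma 11 along every $\gamma_i\times G$. Hence
$$\xi_1f=f_1\cdots f_g\,f_0,\qquad f_i\in\mathrm{Symp}_c(A_i\times G)\ \ (i\ge1),\qquad f_0\in\mathrm{Symp}_c(P\times G).$$

By Lemma 10, each $f_i$ is isotopic to some $\psi_i\times\mathrm{id}$. For $i\ge1$, the map $\psi_i$ is isotopic to a power of a Dehn twist supported in $A_i\setminus\gamma_i$. So $f$ is symplectically isotopic to $\psi\times\mathrm{id}$ with $\psi\in\mathrm{Symp}_c(P)$.

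The map $f$ is homotopic to the identity, and $\pi_1M\to\pi_1B$ is onto. So $\psi$ is trivial in $\mathrm{Mod}(B)$ by (T3)(b). If $g=1$, then $P$ is an annulus and $\psi$ is trivial in $\mathrm{Mod}(P)$. If $g\ge2$, then by (T3)(c) and Moser's theorem, $\psi$ is isotopic in $\mathrm{Symp}_c(P)$ to a product of pairs of opposite twists on the two sides of the $\gamma_i$. Each pair cancels by a symplectic isotopy in $A_i\times G$. Therefore $f\in\mathrm{Symp}_0(M)$. ∎

## 8. Proof of Corollary C

(1) By (R), $\mathrm{Symp}_0$ is a $C^0$-open subgroup of $\mathrm{Symp}$, so it is also closed. It is connected, so it is the component of the identity.

(2) We have $d_{C^0}(f'f^{-1},\mathrm{id})=d_{C^0}(f',f)$. So symplectomorphisms at distance less than $\varepsilon$ have the same mapping class. The mapping class therefore extends to a locally constant function on $\overline{\mathrm{Symp}}$, which gives injectivity.

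(3) By (1), it suffices to show that $\mathrm{Ham}$ is $C^0$-closed in $\mathrm{Symp}_0$. By [LMP, §1.4], this holds under two conditions:

* $\cup[\omega]:H^1(M;\mathbb R)\to H^3(M;\mathbb R)$ is an isomorphism;
* every loop of self-maps based at the identity has the flux of a loop of symplectomorphisms.

The first condition is clear for our manifolds.

For the second, a loop of maps defines a derivation $\partial$ of degree $-1$ on $H^*(M)$. The class $\partial[\omega]$ is its flux, and $\partial$ on $H^1$ is evaluation on an orbit. For $\theta\in H^1$, applying $\partial$ to $\theta[\omega]^2=0$ gives
$$(\partial\theta)[\omega]^2=2\,\theta\,[\omega]\,\partial[\omega].$$
So the orbit class determines the flux, and it suffices to realise each orbit class by a symplectic loop.

Orbits are central in $\pi_1M$, and they are trivial if $\chi(M)\ne0$ [Go]. By the classification of ruled surfaces [LM], the only cases left are products with a torus factor and the nontrivial $S^2$-bundle over $T^2$. For products, translations realise all central classes.

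For the nontrivial bundle, choose an integral basis $\alpha,\beta$ of $H^1$ and a section class $x$ with $x^2=\alpha\beta x$. Applying $\partial$ gives $2\,\partial x=(\partial\alpha)\beta-(\partial\beta)\alpha$, so orbit classes are even. By [LM], the manifold is symplectomorphic to a flat bundle whose holonomies are half-turns about two perpendicular axes. There, translations of the base realise all even classes. ∎
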